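\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\n}{\mathfrak n}
\newcommand{\St}{\operatorname{St}}
\newcommand{\db}{\bar\partial}

\title{Hyperbolicity of symplectic manifolds\\ and the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

Abstract.
We characterize the closed symplectic manifolds of dimension at least six
on which all tame almost complex structures are Kobayashi hyperbolic.
The answer depends only on the fundamental group and the symplectic class.
We also construct such manifolds with nilpotent fundamental group.

\bigskip

MSC: 32Q45, 32Q65, 53D35.

Key words: tame almost complex structure, entire curve, hyperbolicity,
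nilpotent group.

\section{Introduction}

Bangert \cite{Ba} proves that every almost complex structure $J$ tamed by
the standard symplectic form on a torus has an {\it entire curve}, that is,
a nonconstant $J$-holomorphic map defined on $\C$. Following this result,
Gromov \cite{Gr3} proposed to study complex hyperbolicity as a property of
symplectic manifolds. Cattalani \cite{Ca} extends Bangert's theorem to certain
products, Nguyen \cite{Ng} to certain surface bundles, and Liu, Yang and You
\cite{LYY} to nilmanifolds with invariant forms.

We consider the opposite extreme. As in \cite{Ng}, we call a closed symplectic
manifold $(M,\omega)$ {\it hyperbolic} if no smooth $\omega$-tame structure
has an entire curve. The standard sufficient condition is that $\omega$ have
a bounded primitive on the universal cover (see \cite{Gr2,CY,Ca}). It forces
$\pi_1(M)$ to be nonamenable \cite{Ke}. In dimension at least six, the
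$h$-principle gives a necessary condition: $\omega$ must be {\it atoroidal},
that is, have zero integral over every map of a 2-torus. Brunnbauer,
Kotschick and Sch\"onlinner \cite{BKS} show that the two conditions differ.
To our knowledge, it has been open where hyperbolicity lies between them,
and even whether it depends only on the cohomology class of $\omega$.
We settle both questions in dimension at least six.

By a {\it triangulated plane} $\Sigma$ we mean an oriented simplicial
triangulation of $\R^2$ with bounded vertex degrees. Making the triangles
equilateral with unit sides turns $\Sigma$ into a Riemann surface.
We call it {\it parabolic} if it is biholomorphic to $\C$.
Let $\Gamma$ be a group, and let $a\in H^2(\Gamma;\R)$ be represented by an
invariant alternating cocycle $c:\Gamma^3\to\R$.
A {\it positive plane} for $(\Gamma,a)$ is a parabolic triangulated plane with
elements $\gamma_v\in\Gamma$ assigned to its vertices so that
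\begin{itemize}
\item[(i)] $\gamma_v^{-1}\gamma_w$ takes finitely many values on the edges $vw$;
\item[(ii)] for some bounded real 1-cochain $\beta$ on $\Sigma$ and some
$\epsilon>0$, all positively oriented triangles $uvw$ satisfy
$c(\gamma_u,\gamma_v,\gamma_w)+\delta\beta(uvw)\ge\epsilon$.
\end{itemize}
By (i), the choice of $c$ does not matter. If $\omega$ vanishes on $\pi_2(M)$,
then $[\omega]$ comes from a unique class $a_\omega\in H^2(\pi_1(M);\R)$.

\begin{theorem}\label{main}
A closed symplectic manifold $(M,\omega)$ of dimension at least six is
hyperbolic if and only if $\omega$ vanishes on $\pi_2(M)$ and
$(\pi_1(M),a_\omega)$ has no positive plane.
\end{theorem}

In particular, hyperbolicity depends only on the pair $(\pi_1(M),a_\omega)$.
The condition is sufficient in dimension four as well.
We do not know whether it is necessary there.

For nilpotent groups of class at most two the answer is algebraic.
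Let $\Gamma$ be a lattice in a simply connected nilpotent Lie group with Lie
algebra $\n$. Then $H^*(\Gamma;\R)=H^*(\n)$ by Nomizu's theorem \cite{No}, so a
class $a\in H^2(\Gamma;\R)$ has a well defined value $a(x,y)$ on every pair of
commuting elements $x,y\in\n$.

\begin{theorem}\label{nil}
Let $(M,\omega)$ be closed and of dimension at least six. Suppose that
$\pi_1(M)$ contains such a lattice with finite index, and that $[\n,[\n,\n]]=0$.
Then $(M,\omega)$ is hyperbolic if and only if $\omega$ vanishes on $\pi_2(M)$
and $a_\omega(x,y)=0$ for all commuting $x,y\in\n$.
The condition is sufficient in every dimension.
\end{theorem}

Thus a virtually abelian fundamental group rules out hyperbolicity in dimension
at least six. For class two, both of the natural conjectural answers fail.

\begin{theorem}\label{examples}
\begin{itemize}
\item[(i)] For every $n\ge2$ there is a closed hyperbolic symplectic
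$2n$-manifold whose fundamental group is nilpotent of class two. Its symplectic
form has no bounded primitive on the universal cover.
\item[(ii)] For every $n\ge3$ there is a closed atoroidal symplectic
$2n$-manifold, with fundamental group nilpotent of class two, which is not
hyperbolic.
\end{itemize}
\end{theorem}

The main step in Theorem \ref{main} is to make an arbitrary, possibly aperiodic,
positive plane holomorphic for a smooth $J$. The $h$-principle yields a
symplectic immersion assembled from finitely many pieces. Its sheets coincide
on open sets and then part, which unique continuation forbids for holomorphic
curves. We separate the sheets wherever they part by a section of a positive
line bundle, built from peak sections in the manner of Donaldson \cite{Do1}.
Our bookkeeping is that of pattern equivariant functions on tilings \cite{Kl}.

Nilpotent groups with nonzero atoroidal classes go back to Barge and Ghys
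\cite{BG}; see also \cite{BKS}. The role of decomposable bivectors in Theorem
\ref{nil} is similar to their role in Wenger's work \cite{We} on Dehn functions.
The use of Lefschetz fibrations to produce symplectic forms vanishing on
$\pi_2$ follows K\k{e}dra, Rudyak and Tralle \cite{KRT}.

\section{Tame structures and triangulated planes}

All manifolds are connected, and smooth means $C^\infty$.
We write $B(z,r)$ for the open disc in $\C$ with center $z$ and radius $r$,
and put $\D=B(0,1)$.

Fix a structure $J_0$ compatible with $\omega$. The map
$J\mapsto Q=(J_0+J)^{-1}(J_0-J)$ identifies the tame structures with the
$J_0$-antilinear endomorphisms of $TM$ of operator norm less than 1.
A map $f$ of a Riemann surface is $J$-holomorphic exactly when
\begin{equation}\label{CR}
\db_{J_0}f=Q\,\partial_{J_0}f .
\end{equation}
Both conditions on $Q$ are convex. Hence local tame structures that make a given
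map holomorphic can be patched by a partition of unity on $M$.

Let $J$ be tame and let $f:\C\to M$ be $J$-holomorphic. The energy
$E(U)=\int_Uf^*\omega$ is comparable to $\int_U|df|^2$.
We need three standard facts (see \cite{MS}, Chapter 4), in which
$\epsilon_0,l_0,C>0$ depend only on $(M,\omega,J)$.
\begin{itemize}
\item[(E1)] If $E(B(z,r))\le\epsilon_0$, then
$|df(z)|^2\le Cr^{-2}E(B(z,r))$.
\item[(E2)] If $E(\C)<\infty$, then $f$ extends to a $J$-holomorphic sphere.
\item[(E3)] If $\omega$ vanishes on $\pi_2(M)$ and the boundary of a disc $B$
has image of length $l\le l_0$, then $E(B)\le Cl^2$.
\end{itemize}

We use the following case of Gromov's $h$-principle for isosymplectic
immersions, in its relative form (\cite{Gr1}, Section 3.4.2; see also \cite{EM}).

\begin{proposition}\label{hpr}
Let $\dim M\ge6$, let $S$ be a closed disc or a sphere, and let $u:S\to M$ be
smooth. Suppose $\int_Su^*\omega>0$ and $u^*\omega>0$ near $\partial S$.
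Then $u$ is homotopic, relative to a neighborhood of $\partial S$, to an
immersion $u'$ with $u'^*\omega>0$.
\end{proposition}

Indeed, there is an area form on $S$ that equals $u^*\omega$ near $\partial S$
and has the same integral. A formal solution exists because the space of linear
symplectic embeddings $\R^2\to\R^{2n}$ is homotopy equivalent to $S^{2n-1}$.

\begin{lemma}\label{compare}
Let $\alpha$ be a closed 2-form on a closed manifold $X$ that vanishes on
$\pi_2(X)$, and let $c$ represent the corresponding class of $\pi_1(X)$.
Fix a point $o$ of the universal cover $\tilde X$. Let $\Sigma$ be a triangulated
plane and $u:\Sigma\to X$ a Lipschitz map whose lift $\tilde u$ sends each vertex
$v$ within a bounded distance of $\gamma_vo$. Then the cochains
$\Delta\mapsto\int_\Delta u^*\alpha$ and $c\circ\gamma$ differ by the coboundary
of a bounded cochain.
\end{lemma}

\begin{proof}
Write $\alpha=d\lambda$ on $\tilde X$. Choose paths $[\gamma,\gamma']$ from
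$\gamma o$ to $\gamma'o$ equivariantly, and put
$$
l(\gamma,\gamma')=\frac12\Big(\int_{[\gamma,\gamma']}\lambda
-\int_{[\gamma',\gamma]}\lambda\Big).
$$
We may take $c=\delta l$. Let $\kappa(v)$ be the integral of $\lambda$ over a
shortest path from $\gamma_vo$ to $\tilde u(v)$. For an edge $vw$, the number
$$
\int_{vw}\tilde u^*\lambda+\kappa(v)-\kappa(w)-l(\gamma_v,\gamma_w)
$$
is the mean of the integrals of $\lambda$ over two loops of bounded length.
Such loops bound discs of bounded area, since $X$ is compact.
These numbers form the required cochain.
\end{proof}

\section{From entire curves to positive planes}

\begin{proposition}\label{toplane}
Suppose that $\omega$ vanishes on $\pi_2(M)$ and some tame $J$ has an entire
curve $f$. Then $(\pi_1(M),a_\omega)$ has a positive plane.
\end{proposition}

We triangulate $\C$ at the scale at which $f$ has energy $\epsilon_0$.
By (E2), $E(\C)=\infty$. Let $r(z)$ be the largest radius with
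$E(B(z,r(z)))=\epsilon_0$. The function $r$ is positive and 1-Lipschitz.
Consider the maximal closed dyadic squares $S$ whose side $l(S)$ is at most
$\min_Sr/10$. They tile $\C$, and $10\,l(S)\le r\le23\,l(S)$ on $S$.
Hence the sides of touching squares differ by a factor of at most 2.
Join the center of each square to all corners of squares on its boundary.

We obtain a triangulated plane $\Sigma$. Its triangles have finitely many shapes
and have size comparable to $r$. The piecewise affine map $\Sigma\to\C$ is
quasiconformal, so $\Sigma$ is parabolic. By (E1), $f$ is Lipschitz on $\Sigma$.
Many triangles may have almost no energy, and the next lemma compensates for this.

\begin{lemma}\label{count}
There is $C$ such that every finite set $A$ of triangles, with set of boundary
edges $\partial A$, satisfies $\#A\le C(E(A)+\#\partial A)$.
\end{lemma}

\begin{proof}
We will choose a small $\tau\in(0,1/2)$, then a large $K$ and a small $\mu>0$
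depending on $\tau$. The constants $C,c_1$ below do not depend on these numbers.
Call $\Delta\in A$ {\it deep} if all triangles within combinatorial distance $K$
of $\Delta$ belong to $A$ and have energy less than $\mu$. The number of other
triangles of $A$ is at most a constant, depending on $K$ and $\mu$, times
$E(A)+\#\partial A$. So it suffices to show that at most half of the triangles
of $A$ are deep.

Let $\Delta$ be deep, $z\in\Delta$ and $\rho=r(z)$. Let $\Omega$ be the component
of $z$ in the set $\{x\in B(z,3\rho):r(x)>\tau\rho\}$. At most $C\tau^{-2}$
triangles meet the connected set $\bar\Omega$, and at most $C$ triangles meet
any disc $B(x,r(x)/2)$. For large $K$, all triangles that meet these discs with
$x\in\bar\Omega$ are therefore within distance $K$ of $\Delta$. By (E1),
\begin{equation}\label{small}
|df|\le C\sqrt\mu/(\tau\rho)\quad\text{on }\bar\Omega .
\end{equation}
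Since $E(B(z,\rho))=\epsilon_0$, this disc is not contained in $\Omega$ if $\mu$
is small. So it contains a point $x_0\in\partial\Omega$. We have $r(x_0)=\tau\rho$,
hence $|x_0-z|>\rho/2$.

For $\tau\rho<s<\rho/2$ the circle $|x-x_0|=s$ meets $\Omega$, because $\Omega$ is
connected. The circle encloses energy at least $\epsilon_0$. By (\ref{small}) and
(E3) it is not contained in $\Omega$ if $\mu$ is small. Thus every such circle
contains a point of $\partial\Omega$, and at this point $r=\tau\rho$.
In this way we associate with $\Delta$ at least $c_1/\tau$ triangles of $A$,
of size comparable to $\tau\rho$ and within distance $2\rho$ of $z$.

A given triangle $\Delta'$ is associated with at most $C$ triangles $\Delta$.
Indeed, the size of $\Delta'$ determines $\rho$ up to a bounded factor, and
$\Delta$ has size comparable to $\rho$ and lies within $2\rho$ of $\Delta'$.
Hence there are at most $(C\tau/c_1)\,\#A$ deep triangles.
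It remains to take $\tau$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{toplane}]
We use the usual duality between isoperimetric inequalities and bounded
primitives (compare \cite{BW}). Put $\phi(\Delta)=E(\Delta)-1/C$, with $C$ from
Lemma \ref{count}. Then $\sum_A\phi+\#\partial A\ge0$ for all finite $A$.
Applying this to the superlevel sets of a finite 2-chain $h\ge0$, we get
$$
\max_{|\beta|\le1}\sum_\Delta h(\Delta)\big(\phi(\Delta)+\delta\beta(\Delta)\big)
=\sum_\Delta h(\Delta)\phi(\Delta)+\|\partial h\|_{l^1}\ge0 .
$$
By the minimax theorem, for every finite set of triangles there is a cochain
$|\beta|\le1$ with $\phi+\delta\beta\ge0$ on that set. By compactness, one cochain
serves all triangles. Let $\gamma_vo$ be a point of the orbit of $o$ nearest to
$\tilde f(v)$. Condition (i) holds because $f$ is Lipschitz on $\Sigma$, and
(ii) follows from Lemma \ref{compare}.
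\end{proof}

\section{From positive planes to entire curves}

\begin{proposition}\label{tocurve}
Let $\dim M=2n\ge6$ and let $\omega$ vanish on $\pi_2(M)$. If $\Sigma$ is a
positive plane for $(\pi_1(M),a_\omega)$, then there are a smooth tame structure
$J$ and a $J$-holomorphic immersion $\Sigma\to M$.
\end{proposition}

The proof takes five steps.

\medskip
{\bf Step 1. A symplectic immersion.}
Map the vertices to a base point of $M$ and the edges $vw$ to loops representing
$\gamma_v^{-1}\gamma_w$, and extend this map over the triangles. Finitely many
loops and discs suffice, so we get a Lipschitz map $u$. By Lemma \ref{compare},
$\int_\Delta u^*\omega+\delta\beta(\Delta)\ge\epsilon$ for some bounded $\beta$.
Round $\beta$ to multiples of $\epsilon/10$. To the loop of each edge append a
contractible loop that bounds the symplectic area prescribed by $\beta$.
We still use finitely many loops, and now the boundary of every triangle bounds
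a disc of area at least $\epsilon/2$.

Color the vertices with finitely many colors so that distinct vertices at
combinatorial distance at most 100 have different colors. This is possible because
the degrees are bounded. Refine the coloring so that the loop of an edge depends
only on the colors of its ends. The {\it type} $\lambda(p)$ of a vertex $p$ is the
isomorphism class of the oriented colored ball of radius 20 centered at $p$.
There are finitely many types. The isomorphism between two balls of the same type
is unique, and it is conformal. In Steps 1 and 2 we make identical choices wherever
the colored triangulation looks the same. Every object in these steps will be
determined near a point by the colored triangulation within distance 10 of it.

Map a small disc about each vertex onto a small symplectic disc through the base
point. Change the loops slightly so that they become immersed and agree with these
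maps near their ends. Then thicken each loop $\ell$ to a symplectic strip. This is
possible because the condition $\omega(\dot\ell,\xi)>0$ on the transverse derivative
$\xi$ is convex. The areas enclosed by the triangles remain positive. By Proposition
\ref{hpr} we obtain a smooth immersion $\Psi:\Sigma\to M$ with $\Psi^*\omega>0$.

\medskip
{\bf Step 2. A positive subbundle of the normal bundle.}
The closed star $\St(p)$ of a vertex is a disc. Let $O_p$ be the interior of its
regular neighborhood in the second barycentric subdivision. Let $\zeta_p:O_p\to\D$
be a conformal bijection with $\zeta_p(p)=0$. There is $\rho_0<1$ such that
$|\zeta_p|<\rho_0$ on $\St(p)$ for all $p$. Patching the metrics $|d\zeta_p|^2$, we get
a smooth conformal metric of bounded geometry on $\Sigma$.

Let $L$ be the holomorphic line bundle of the divisor consisting of all vertices,
with canonical section $\sigma$. Choose a smooth subharmonic function $h$ on $\D$
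which is strictly subharmonic for $|\zeta|\le\rho_0$ and equals $\log|\zeta|^2$ near
the unit circle. The formula
$$
\log|\sigma|^2=\sum_p\big(\log|\zeta_p|^2-h(\zeta_p)\big),
$$
whose terms are extended by zero, defines a metric on $L$ of uniformly positive
curvature.

Fix $\rho_0<\rho_1<\rho_2<1$ and put $s_p=(\rho_1/\zeta_p)^m\sigma$ on the annulus
$\rho_0\le|\zeta_p|\le\rho_2$, which contains no vertices. Fix $m$ so large that
$|s_p|$ has negative radial derivative, exceeds 2 on the inner circle, and is less
than $1/2$ on the outer circle. For $1\le t\le2$ let $Z_p(t)\subset O_p$ be the closed
disc bounded by the smooth curve $|s_p|=t$. These discs shrink as $t$ grows, and
they contain $\St(p)$ in their interiors. Let $0\le\theta_p\le1$ be a smooth function
with compact support in the open annulus, equal to 1 where $1/2\le|s_p|\le2$.

Let $N\subset\Psi^*TM$ be the symplectic normal bundle of $\Psi$, with a compatible
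complex structure. Its complex rank is $n-1\ge2$. The linear embeddings of $\C$ in
$\C^{n-1}$ form a simply connected space. Hence for every $k$ we can construct,
first near the vertices, then near the edges, and then on the triangles, a splitting
of smooth complex bundles
$$
N=L^k\oplus N' .
$$
Choose a connection on $N'$. Together with the Chern connection of $L^k$ it defines
an operator $\db$ on $N$. If $\lambda(p)=\lambda(p')$, then the canonical map
$O_p\to O_{p'}$ identifies all objects constructed so far.

\medskip
{\bf Step 3. Separation by peak sections.}
Consider a pair of points $(z,z')$ of $\Sigma$. A vertex $p$ with $z\in O_p$ is
{\it matched} if there is a vertex $p'$ of the same type such that the canonical map
$O_p\to O_{p'}$ takes $z$ to $z'$. Otherwise $p$ is {\it unmatched}. We use the same
terms for the vertices $p'$ with $z'\in O_{p'}$. The {\it point} of a vertex means $z$
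in the first case and $z'$ in the second.

We call $(z,z')$ {\it parallel} if some vertex $p$ with $z\in\St(p)$ is matched.
Neighborhoods of $z$ and $z'$ are then identified, along with $\Psi$ and the bundles.
Suppose that $(z,z')$ is parallel, $z\in O_q$, and a vertex $q'$ of type $\lambda(q)$
lies within distance 5 of $z'$. The isomorphism of the balls about $q$ and $q'$ takes
the smallest simplex containing $z$ to a nearby simplex with the same colors. This must
be the smallest simplex containing $z'$, so $q$ is matched. Hence, for a parallel pair,
all unmatched vertices, from both sides, have different types.

Up to isomorphism of their colored neighborhoods of radius 30, there are finitely many
pairs of closed triangles. We call them {\it models}. All quantities below, apart from
the correction $w$, are determined by the model. We regard sets of pairs $(z,z')$ as
subsets of the disjoint union of the models, which is compact.

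For $1\le t\le2$ let $\mathcal S_t$ be the set of parallel pairs such that
\begin{itemize}
\item[(a)] no unmatched vertex $p$ has its point in the interior of $Z_p(t)$;
\item[(b)] some unmatched vertex $p$ has its point in $Z_p(1)$.
\end{itemize}
For parallel pairs, the model determines which vertices are matched. Hence the sets
$\mathcal S_t$ are compact. They decrease to $\mathcal S_1$ as $t\downarrow1$.

\begin{lemma}\label{separate}
For large $k$ there are $\eta>0$, $t\in(1,2)$, complex numbers $c_\lambda$ indexed by
the types, and a smooth section $w$ of $L^k$ with $|w|\le\eta/4$, such that the section
$W=\sum_pc_{\lambda(p)}\theta_ps_p^k$ satisfies
\begin{equation}\label{sep}
|W(z)-W(z')|>\eta\quad\text{on }\mathcal S_t,
\qquad \db(W+w)=g:=\sum_pg_p .
\end{equation}
Here $g_p$ is supported in $Z_p(2)$ and depends only on $\lambda(p)$.
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $k$. Choose the numbers $c_\lambda$
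independently and uniformly in $\D$. Near a parallel pair, the terms of the matched
vertices cancel in $W(z)-W(z')$. At a point of $\mathcal S_1$, all remaining terms
have $|s_p|\le1$, and one has $|s_p|=\theta_p=1$. The coefficient of that term is
independent of the others. So at this point the probability that
$|W(z)-W(z')|<3\eta$ is at most $9\eta^2$.

The set $\mathcal S_1$ lies on finitely many arcs of the curves $|s_p|=1$, which do not
depend on $k$. Within distance $1/k$ of $\mathcal S_1$, the covariant derivative of the
difference along these arcs is at most $Ck$. Hence $\mathcal S_1$ contains at most
$C'k/\eta$ test points such that the lower bound $3\eta$ at the test points implies the
lower bound $2\eta$ on $\mathcal S_1$. The probability of failure is at most $9C'k\eta$.
Take $\eta=1/(10C'k)$ and fix successful coefficients. By compactness, the first
assertion of (\ref{sep}) holds for $t$ close to 1.

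Write $\db W=g+e$, where $g$ collects the terms $c_{\lambda(p)}s_p^k\,\db\theta_p$ on the
sets $|s_p|\ge2$, and $e$ collects those on the sets $|s_p|\le1/2$. Then
$|e|\le C2^{-k}$. On $(0,1)$-forms with values in $L^k$ we have the Weitzenb\"ock formula
$$
2\db\db^*=\nabla^*\nabla+\kappa_k,
$$
where the function $\kappa_k$ is at least $k/C$ for large $k$. Solve $\db\db^*v=-e$ with
zero boundary values on an exhaustion of $\Sigma$. The maximum principle gives
$|v|\le Ck^{-1}\sup|e|$, so a subsequence converges to a global solution with the same
bound. Interior estimates on discs of radius $k^{-1/2}$ give
$|\nabla v|\le Ck^{-1/2}\sup|e|$. Thus $w=\db^*v$ satisfies $\db w=-e$ and
$|w|\le C2^{-k}\le\eta/4$ for large $k$.
\end{proof}

From now on $k,\eta,t,W,w$ are fixed.

\medskip
{\bf Step 4. General position.}
Fix a Riemannian metric on $M$ and put $\hat\Psi(z,\nu)=\exp_{\Psi(z)}\nu$ for
$\nu\in N_z$. This map is a local diffeomorphism on a neighborhood of the zero section
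of fixed radius. For every type $\lambda=\lambda(p)$ choose a small smooth section
$b_\lambda=(b^1_\lambda,b^2_\lambda)$ of $L^k\oplus N'$ with
$$
\operatorname{supp}b^1_\lambda\subset Z_p(t),\qquad
\operatorname{supp}b^2_\lambda\subset Z_p(1).
$$
Put $b=(b^1,b^2)=\sum_pb_{\lambda(p)}$ and $G(z)=\hat\Psi(z,b(z))$.

\begin{lemma}\label{generic}
For generic small $b_\lambda$, the equality $G(z)=G(z')$ implies that every vertex $p$
whose point lies in $Z_p(t)$ is matched. In particular, $(z,z')$ is parallel.
\end{lemma}

\begin{proof}
First consider the open set of pairs for which a given vertex $p$ is unmatched and $z$
lies in the interior of $Z_p(t)$. A variation of $b_{\lambda(p)}$ supported near $z$
moves $b(z)$ in any direction of $N_z$ and does not affect $G$ near $z'$. Together with
the variations of $z$, it moves $G(z)$ in all directions of $TM$. So the map
$(b,z,z')\mapsto(G(z),G(z'))$ is transverse to the diagonal. Since $4<2n$, the
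parametric transversality theorem excludes these coincidences for generic $b$.

All remaining coincidences are therefore parallel pairs, and they satisfy $b(z)=b(z')$.
The parallel pairs for which $p$ is unmatched and $z\in\partial Z_p(t)$ lie on countably
many curves. For them $z$ is interior to $Z_p(1)$, so variations of $b^2_{\lambda(p)}$
move $b^2(z)-b^2(z')$ in all directions of $N'_z$. The real rank of $N'$ is at least 2,
so generically these coincidences do not occur either.
\end{proof}

{\bf Step 5. The almost complex structure.}
For $\epsilon>0$ consider the equation
\begin{equation}\label{graph}
\db\nu=\db b+\epsilon g
\end{equation}
for sections $\nu$ of $N$. Let $\hat J$ be the almost complex structure on the total
space of $N$ which agrees with the given one on the fibers, makes the projection
holomorphic, and has the solutions of (\ref{graph}) as its holomorphic sections.
If the right side is replaced by zero, then $\hat\Psi^*\omega$ tames $\hat J$ along the
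zero section. Fix $b$ as in Lemma \ref{generic} and sufficiently small in $C^1$. Then for
small $\epsilon$ the form $\hat\Psi^*\omega$ tames $\hat J$ near the set
$$
T_\epsilon=\{(z,\,b(z)+\epsilon W(z)+\epsilon y):\ z\in\Sigma,\ y\in L^k_z,\
|y|\le\eta/4\}.
$$
Every point of $T_\epsilon$ defines, by $\hat\Psi$, a germ of a tame structure on $M$.

\begin{lemma}\label{germs}
For small $\epsilon$, points of $T_\epsilon$ with the same image in $M$ define the same
germ.
\end{lemma}

\begin{proof}
Otherwise there are $\epsilon_j\to0$ and points $(z_j,\nu_j)$, $(z'_j,\nu'_j)$ of
$T_{\epsilon_j}$ with the same image and different germs. We may assume that the pairs
$(z_j,z_j')$ lie in one model and converge to $(z,z')$. Then $G(z)=G(z')$.
By Lemma \ref{generic}, the pair $(z,z')$ is parallel, and no unmatched vertex $p$ has its
point in $Z_p(t)$. Identify neighborhoods of $z$ and $z'$. On small neighborhoods, the
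two copies of each of $\hat\Psi$, $b^1$ and $g$ agree, and $b(z)=b(z')$.

The map $\hat\Psi$ is injective near $(z,b(z))$. So for large $j$ the identification takes
$(z_j,\nu_j)$ to $(z_j',\nu_j')$. Comparing the components in $L^k$, we get
$|W(z_j)-W(z'_j)|\le\eta/2$. By (\ref{sep}), $(z,z')\notin\mathcal S_t$.
Since condition (a) holds, condition (b) fails. Therefore the two copies of $b^2$ agree
near $z$ as well. Hence so do the two copies of (\ref{graph}), and the germs coincide for
large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tocurve}]
Fix $\epsilon$ as in Lemma \ref{germs}. By Lemma \ref{separate}, the section
$\nu=b+\epsilon(W+w)$ solves (\ref{graph}) and lies in $T_\epsilon$.
Let $f=\hat\Psi\circ\nu$.

The set $T_\epsilon$ is a union of copies of finitely many compact pieces, which lie over
the model triangles. A point $x\in M$ has finitely many preimages in these pieces, and they
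all define the same germ $J_x$. If there are none, take any tame germ. By compactness, all
points of the pieces whose images are close to $x$ are close to these preimages. So $x$ has
a neighborhood $U_x$ such that $f$ is $J_x$-holomorphic on the whole of $f^{-1}(U_x)$.
Patching the structures $J_x$ by means of (\ref{CR}) gives $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\omega$ does not vanish on $\pi_2(M)$, then Proposition \ref{hpr} and general position
give an embedded symplectic sphere. It is holomorphic for some tame $J$, so $M$ is not
hyperbolic. If $\omega$ vanishes on $\pi_2(M)$, the theorem follows from Propositions
\ref{toplane} and \ref{tocurve}, because $\Sigma$ is biholomorphic to $\C$.
\end{proof}

\section{Cup products and nilpotent groups}

A class $h\in H_2(X;\R)$ defines the skew form
$h^\sharp(\xi,\xi')=\langle\xi\cup\xi',h\rangle$ on $H^1(X;\R)$. We call $h$ {\it planar}
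if the rank of $h^\sharp$ is at most 2. Continuous maps take planar classes to planar
classes.

\begin{proposition}\label{cup}
Let $(M,\omega)$ be a closed symplectic manifold of any dimension. If $[\omega]$ vanishes
on all planar classes, then $(M,\omega)$ is hyperbolic.
\end{proposition}

\begin{proof}
Suppose that $f$ is an entire curve for a tame $J$. Spherical classes are planar,
so $E(\C)=\infty$ by (E2).

We claim that for every $j$ there is a disc $B_j$ with $E_j:=E(B_j)\ge j$ and
$E(2B_j)\le100E_j$. Start with any disc $B$ of energy at least $j$, and let $r$ be its
radius. The disc $2B$ is covered by 36 discs of radius $r/2$ with centers in $3B$. If
$E(2B)>100E(B)$, one of them has energy greater than $2E(B)$, and we replace $B$ by it.
All discs obtained in this way lie in a bounded set. So the process stops, which proves
the claim.

Let $f_j$ be the restriction of $f$ to $2B_j$, rescaled to $2\D$. For a 2-form $\alpha$ on
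$M$, the measures $E_j^{-1}f_j^*\alpha$ have bounded mass. If $\alpha=d\lambda$, they tend
weakly to zero, because for every test function $\varphi$
$$
\Big|\int\varphi\,f_j^*d\lambda\Big|=\Big|\int d\varphi\wedge f_j^*\lambda\Big|
\le C\sqrt{E_j}.
$$
After passing to a subsequence, we get a measure $m$ on $2\D$ with values in $H_2(M;\R)$
such that $E_j^{-1}f_j^*\alpha\to\langle[\alpha],m\rangle$ for all closed $\alpha$.
The measure $\langle[\omega],m\rangle$ has mass at least 1 on $\bar\D$.

Let $\xi^1,\dots,\xi^d$ be closed forms giving a basis of $H^1(M;\R)$. Write
$f_j^*\xi^i=\sqrt{E_j}\,dy_j^i$, where $y^i_j$ has mean zero. The functions $y_j^i$ are
bounded in $W^{1,2}(2\D)$. We may assume that they converge to functions $y^i$, weakly in
$W^{1,2}$ and strongly in $L^2$. Then
$$
dy_j^i\wedge dy_j^l=d(y_j^i\,dy_j^l)\longrightarrow dy^i\wedge dy^l
$$
as distributions. This is the classical weak continuity of Jacobians. It shows that
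$\langle\xi^i\cup\xi^l,m\rangle=dy^i\wedge dy^l$. The matrix on the right has rank at most 2
almost everywhere. Hence the density of $m$ with respect to its total variation takes planar
values almost everywhere. Therefore $\langle[\omega],m\rangle=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nil}]
Let $\Gamma\subset\pi_1(M)$ be the lattice and $P$ the corresponding nilmanifold.
In view of Theorem \ref{main}, we may assume that $\omega$ vanishes on $\pi_2(M)$.
Represent the restriction of $a_\omega$ to $\Gamma$ by a left invariant form
$a\in\Lambda^2\n^*$.

Suppose that $[x,y]=0$ and $a(x,y)>0$. The map $u(s,t)=\exp(sx+ty)$ from $\R^2$ to $P$ is
Lipschitz, and $u^*a=a(x,y)\,ds\wedge dt$. By Lemma \ref{compare}, the regular triangulation
of $\R^2$ gives a positive plane for $(\Gamma,a)$, hence for $(\pi_1(M),a_\omega)$.
By Theorem \ref{main}, $M$ is not hyperbolic.

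Conversely, let $a$ vanish on all commuting pairs. Since $[\n,\n]$ is central, $a$ belongs to
$\Lambda^2V^*$, where $V=\n/[\n,\n]=H_1(P;\R)$. The same holds for the exact forms $d\xi$,
$\xi\in\n^*$. Let $h\in H_2(P;\R)$ be planar. Then $h^\sharp=\bar x\wedge\bar y$, where
$\bar x,\bar y\in V$ are the images of some $x,y\in\n$. For all $\xi$ we have
$0=\langle d\xi,h\rangle=-\xi([x,y])$. So $x$ and $y$ commute, and
$\langle a,h\rangle=a(x,y)=0$.

On the finite cover of $M$ with group $\Gamma$, the symplectic class is the pullback of $a$
by a map to $P$. So it vanishes on planar classes, and the cover is hyperbolic by Proposition
\ref{cup}. Entire curves lift to the cover, hence $M$ is hyperbolic too.
\end{proof}

\section{Symplectic manifolds with nilpotent fundamental group}

For Theorem \ref{examples} we have to prescribe the symplectic class along with the
fundamental group.

\begin{proposition}\label{four}
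Let $P$ be a closed nilmanifold and let $0\ne a\in H^2(P;\R)$. Then there are a finite cover
$P'$ of $P$, a closed symplectic 4-manifold $(M,\omega)$ and a map $\Phi:M\to P'\times P'$
such that $\Phi$ induces an isomorphism of fundamental groups and
$[\omega]=\Phi^*(a_1+a_2)$. Here $a_i$ is the pullback of $a$ from the $i$-th factor.
\end{proposition}

\begin{proof}
We may change the sign of $a$, since we can change the sign of $\omega$ at the end.

We first construct a Lefschetz fibration. By Gompf's theorem \cite{Go}, every finitely
presented group is the fundamental group of a closed symplectic 4-manifold. Let $Y$ be such a
manifold for $\pi_1(P)$. The classifying map $Y\to P$ is injective on $H^2$, and we keep the
notation $a$ for the pullback. After a small perturbation, the symplectic class of $Y$ is
rational and has nonzero product with $a$. We may assume that the product is positive.

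By Donaldson \cite{Do2}, $Y$ has a Lefschetz pencil with fibers dual to a large multiple of
this class. By Smith \cite{Sm}, all fibers can be taken irreducible. Blowing up the base points
gives a Lefschetz fibration $\pi:Z\to S^2$. Its fibers are connected, and $a$ has a value $A>0$
on them. There are at least two exceptional spheres $E,E'$, and they are disjoint sections of
square $-1$.

Let $\sigma$ be an area form on $S^2$ of total area 1. The Thurston--Gompf construction
(\cite{GS}, Theorem 10.2.18 and its proof) gives a closed form in the class $a$ whose sum
$\Omega$ with $C\pi^*\sigma$ is symplectic for all large $C$ and is positive on the fibers at
their regular points. Fix $C$ so that $\Omega$ is also positive on $E$.

Let $U\subset S^2$ be a closed disc with all critical values in its interior, and put
$Z_U=\pi^{-1}(U)$. The fundamental group of a regular fiber maps onto $\pi_1(Z_U)$. Moreover,
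the inclusions induce isomorphisms
\begin{equation}\label{pi}
\pi_1(Z_U\setminus E)=\pi_1(Z_U)=\pi_1(Z).
\end{equation}
Indeed, removing $E$ from $Z$ amounts to removing a point from the blow-down, and the meridian
of a regular fiber bounds a disc in $E'$.

Now pull everything back to a cover $P'\to P$ of large degree, choose one lift of $E$, and keep
the notation. The fibers stay connected and (\ref{pi}) remains true. The number $A$ is multiplied
by the degree, while $C$ does not change. So we may assume that $A>2C$. Put $\Gamma=\pi_1(P')$,
and let $\varphi:Z\to P'$ be the classifying map.

Next we replace the base by a copy of the fiber. Let $F$ be the fiber over a point
$t_0\notin U$, and let $x_0$ be the point of $F\cap E$. Choose an orientation preserving branched
double covering $h:F\to S^2$ with $h(x_0)=t_0$, unbranched over $U\cup\{t_0\}$. Choose an area
form $\tau$ on $F$ of total area $A-2C$. Put
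$$
X=\{(z,x)\in Z\times F:\ \pi(z)=h(x)\},\qquad \omega_X=(\Omega\oplus\tau)|_X .
$$
The second projection makes $X$ a Lefschetz fibration over $F$. We have
$\omega_X^2=\Omega^2+2\Omega\wedge\tau$, and both terms are nonnegative. The first is positive at
the critical points of the fibration, and the second is positive elsewhere. So $\omega_X$ is
symplectic. Since $Ch^*\sigma+\tau$ has integral $A$,
$$
[\omega_X]=\Phi_1^*(a_1+a_2)=\Phi_2^*(a_1+a_2),
$$
where $\Phi_1(z,x)=(\varphi(z),\varphi(x))$ and $\Phi_2(z,x)=(\varphi(x),\varphi(z))$.

The kernel of $\pi_1(X)\to\pi_1(F)$ is the image of the fundamental group of the fiber. It is a
quotient of $\pi_1(Z_U)$, because $X$ contains a copy of $Z_U$. By (\ref{pi}), the first projection
maps it isomorphically onto $\pi_1(Z)=\Gamma$. Thus $\pi_1(X)=\Gamma\times\pi_1(F)$.

The preimage of $E$ in $X$ is a symplectic section of square $-2$. It meets the fiber
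$F\times\{x_0\}$ once, transversally and positively. Smoothing this node gives a symplectic surface
$D\cong F\#F$ with $D^2=0$. The map $\pi_1(D)\to\pi_1(X)$ is the composition of the natural
surjections
\begin{equation}\label{surj}
\pi_1(D)\to\pi_1(F)\times\pi_1(F)\to\Gamma\times\pi_1(F).
\end{equation}
By (\ref{pi}), the meridian of $D$ is contractible in $X\setminus D$. Hence
$\pi_1(X\setminus D)=\pi_1(X)$. Let $\psi$ be an orientation preserving diffeomorphism of $D$
which exchanges the two copies of $F$. By Moser's theorem we may take it to preserve
$\omega_D=\omega_X|_D$.

Finally, we take the symplectic sum \cite{Go} of two copies of $X$ along $\psi$. A neighborhood of
$D$ is the product of $D$ and a disc, with the form $\omega_D+ds\wedge d\theta$. Here $(r,\theta)$
are polar coordinates and $s=r^2/2$. In both copies replace $D$ by $D\times S^1$, and glue the
boundaries using
$$
(x,s,\theta)\mapsto(\psi(x),-s,-\theta).
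$$
We obtain a closed symplectic manifold $(M,\omega)$. The maps $\Phi_1|_D$ and $\Phi_2\circ\psi$
induce the same homomorphism of fundamental groups, so they are homotopic. Deform $\Phi_1$ on the
first copy and $\Phi_2$ on the second so that near $D$ they factor through the projection to $D$
and correspond under $\psi$. Together they define a smooth map $\Phi:M\to P'\times P'$.

By van Kampen's theorem, $\pi_1(M)$ is the quotient of $\pi_1(D)$ by the kernel of (\ref{surj}) and
the image of this kernel under $\psi$. The quotient is $\Gamma\times\Gamma$, and $\Phi$ induces
the isomorphism.

It remains to identify the class of $\omega$. Let $\alpha$ be a closed form representing $a_1+a_2$.
On the $i$-th copy write $\omega_X=\Phi_i^*\alpha+d\lambda_i$. The form
$\lambda_1|_D-\psi^*(\lambda_2|_D)$ is closed. The classes pulled back from the bases of the two
fibrations span $H^1(D)=H^1(F)\oplus H^1(F)$. So by adding closed forms to $\lambda_1$ and
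$\lambda_2$ we can make this difference zero. Near $D$ the form
$\lambda_i-\lambda_i|_D-s\,d\theta$ is closed and restricts to zero on $D$, hence it is exact there.
After adding exact forms, we have $\lambda_i=\lambda_i|_D+s\,d\theta$ near $D$. The gluing map
preserves $s\,d\theta$. Hence the forms $\lambda_i$ fit together to a primitive of
$\omega-\Phi^*\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
Let $H\subset\Lambda^2\R^4$ be a 3-dimensional subspace defined over $\Q$. Define a Lie algebra by
$$
\n=\R^4\oplus(\Lambda^2\R^4/H),\qquad [x,y]=\bar x\wedge\bar y\bmod H,
$$
where $\bar x$ is the component of $x$ in $\R^4$. Its rational structure gives a lattice and a
nilmanifold $P$. Choose a rational form $a\in\Lambda^2(\R^4)^*$ that does not vanish on $H$. The
exact invariant 2-forms are those in the annihilator of $H$, so $a\ne0$ in $H^2(P;\R)$.

Take the product of $n$ copies of the manifold given by Proposition \ref{four}. A multiple of its
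symplectic class is integral. By Donaldson \cite{Do1}, such a manifold of dimension at least six
contains a closed symplectic submanifold of codimension two whose inclusion induces an isomorphism
on $\pi_1$. Repeating this, we get a closed symplectic $2n$-manifold $(M,\omega)$. Its fundamental
group is a lattice in the group with Lie algebra $\n^{\oplus2n}$. The form $\omega$ vanishes on
$\pi_2(M)$, and $a_\omega=a_1+\dots+a_{2n}$.

Elements $x,y\in\n$ commute exactly when $\bar x\wedge\bar y\in H$. A bivector $\xi$ on $\R^4$ is
decomposable exactly when $\xi\wedge\xi=0$. Write $e_{ij}=e_i\wedge e_j$.

For (i), let $H$ be spanned by
$$
e_{12}+e_{34},\qquad e_{13}-e_{24},\qquad e_{14}+e_{23}.
$$
In this basis $\xi\wedge\xi$ is proportional to $p^2+q^2+r^2$. So $\bar x\wedge\bar y=0$ for all
commuting $x,y$, and $M$ is hyperbolic by Theorem \ref{nil}. A bounded primitive of $\omega$ on the
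universal cover would give a bounded primitive of the volume form $\omega^n$. By Stokes' formula,
the volume of balls would then grow exponentially, which is impossible for a nilpotent group.

For (ii), let $H$ be spanned by
$$
e_{12}+e_{34},\qquad e_{13}-e_{24},\qquad e_{14}-3e_{23}.
$$
Now $\xi\wedge\xi$ is proportional to $p^2+q^2-3r^2$. The real zeros of this form span $H$, so
$a(x,y)\ne0$ for some commuting $x,y$. By Theorem \ref{nil}, $M$ is not hyperbolic if $n\ge3$.
On the other hand, the form has no nontrivial rational zeros. A map of a 2-torus to $P$ gives two
commuting rational elements $x,y\in\n$, and the integral of $a$ over it equals
$a(\bar x\wedge\bar y)=0$. Hence $\omega$ is atoroidal.
\end{proof}

\end{document}
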